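\documentclass{amsart}
\usepackage{amssymb,amscd}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
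\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}

\begin{document}

\title[The lattice of Chern characters]{The lattice of Chern characters of a smooth and proper $\bZ/2$-graded category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14A22, 19D55, 16E40, 14F30}
\keywords{$\bZ/2$-graded dg categories, Chern character, noncommutative Hodge theory, topological Hochschild homology, cyclotomic Frobenius}

\begin{abstract}
We prove that the Chern characters of a smooth and proper $\bZ/2$-graded dg category over a field of characteristic zero form a lattice. That is, the image of algebraic $K$-theory in Hochschild homology, in all degrees together, is a finitely generated abelian group, and a basis of this group stays linearly independent over the ground ring. This is what the conjectural Betti structure of noncommutative Hodge theory predicts for algebraic classes.

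We deduce that every endofunctor has a characteristic polynomial with integer coefficients on even and on odd Hochschild homology separately. The main step is a bound on denominators at an arbitrary prime, with no hypothesis of good reduction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Chern characters of vector bundles on a smooth projective complex variety are defined algebraically, as elements of Hodge cohomology. Nevertheless they lie in a finitely generated abelian group, and the linear relations among them are generated by relations with rational coefficients. The reason is transcendental: the Chern character factors through topological $K$-theory. For the same reason, algebraic correspondences act on cohomology with integral characteristic polynomials.

The Chern character makes sense for any smooth and proper dg category, with values in Hochschild homology. Many of the categories which arise in singularity theory and mirror symmetry, such as categories of matrix factorizations and Fukaya categories of Fano manifolds, are only $\bZ/2$-graded. Katzarkov, Kontsevich and Pantev \cite[\S 2.2]{KKP} conjectured that the periodic cyclic homology of every smooth and proper $\bZ/2$-graded category over $\bC$ carries a functorial noncommutative Hodge structure, and in particular a rational structure. One expects it to come from a lattice. For $\bZ$-graded categories Blanc \cite{Blanc} constructed a candidate, and his lattice conjecture asserts that it has the right size.

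A general category has no underlying topological space, however, and so the classical argument for the discreteness of Chern characters is unavailable. The Euler form shows that the Grothendieck group modulo \emph{numerical} equivalence is finitely generated \cite[Theorem~1.2]{TVdB}, but it gives no information about classes in its kernel. Similarly, the Lefschetz formula does not detect eigenvalues which cancel between even and odd Hochschild homology. In this paper we prove the discreteness of Chern characters for all smooth and proper $\bZ/2$-graded categories in characteristic zero (see Theorem~\ref{thm:imain}). We use $p$-adic trace methods at every prime as a substitute for topology. We do not construct a Betti structure on the whole of periodic cyclic homology, and so we do not prove the two conjectures above.

\subsection*{Statement of results}

Let $k$ be a field of characteristic zero. By a \emph{$\bZ/2$-graded category} over $k$ we mean a small idempotent-complete stable $\infty$-category $\cA$ which is linear over $k[\beta^{\pm1}]$, where $\beta$ has degree $2$. We write $HH_*(\cA)$ for its Hochschild homology relative to $k[\beta^{\pm1}]$. If $\cA$ is smooth and proper, this is a free graded $k[\beta^{\pm1}]$-module of finite rank
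\[
d(\cA)=\dim_k HH_0(\cA)+\dim_k HH_1(\cA).
\]
Let $K$ denote non-connective algebraic $K$-theory, and put
\[
\Gamma_n(\cA)=\mathrm{im}\bigl(\ch\colon K_n(\cA)\longrightarrow HH_n(\cA)\bigr),
\qquad
\Gamma_*(\cA)=\bigoplus_{n\in\bZ}\Gamma_n(\cA).
\]
Thus $\Gamma_0(\cA)$ is the group of objects modulo homological equivalence, the analogue of the N\'eron--Severi group.

\begin{theorem}\label{thm:imain} (see Proposition~\ref{prop:rational} and Theorem~\ref{thm:main})
Let $\cA$ be a smooth and proper $\bZ/2$-graded category over a field $k$ of characteristic zero. Then $\Gamma_*(\cA)$ is a finitely generated free abelian group of rank at most $d(\cA)$, and the map
\[
\Gamma_*(\cA)\otimes_{\bZ}k[\beta^{\pm1}]\longrightarrow HH_*(\cA)
\]
is injective.
\end{theorem}

The field $k$ is arbitrary; it may be $\bC$ or a Novikov field. Categories graded by $\bZ$ or by $\bZ/2m$ are covered by extension of scalars to $k[\beta^{\pm1}]$.

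The injectivity follows from a Frobenius congruence at large primes. Most of the work goes into finite generation. Here one cannot discard any primes, and one cannot assume that objects extend over an integral model: the category may have bad reduction at $p$, and infinitely many objects, defined over larger and larger fields, have to be treated at once. The following local statement handles both problems.

\begin{theorem}\label{thm:ilocal} (see Theorem~\ref{thm:local})
Let $F$ be a finite extension of $\bQ_p$, let $\cA$ be a smooth and proper $\bZ/2$-graded category over $F$, and let $x_1,\dots,x_r\in K_n(\cA)$ have linearly independent Chern characters. There is an integer $m$ with the following property. If $C/F$ is a complete algebraically closed extension and $y\in K_n(\cA\otimes_FC)$ satisfies $\ch(y)=\sum c_i\ch(x_i)$ with $c_i\in\bQ$, then $p^mc_i\in\bZ_{(p)}$ for all $i$.
\end{theorem}

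We outline the proof. We choose an integral form $B$ of $F[\beta^{\pm1}]$ which carries a nontrivial circle action. This gives a symmetric monoidal invariant $G(-)$ of $B$-linear categories, with coefficients in a power series ring $\fS=W[[z]]$. The iterated cyclotomic Frobenius maps the Hochschild homology of the generic fibre to the fibre of $G(-)$ at each of a sequence of points of $\Spec\fS$. These points approach the boundary of the open unit disc. The image of any single Chern character is integral in the limit (Proposition~\ref{prop:almost}). On the other hand, a Fredholm argument produces functionals which detect $x_1,\dots,x_r$, and whose determinant is a nonzero bounded analytic function near the boundary. The valuation of such a function at our points has a finite limit, and this limit is the integer $m$.

\subsection*{Applications}

Theorem~\ref{thm:imain} applies to the category of endofunctors of $\cA$. Together with a Frobenius congruence, it gives the following integrality statement.

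\begin{theorem}\label{thm:ichar} (see Theorem~\ref{thm:char})
Let $\Phi$ be a $k[\beta^{\pm1}]$-linear endofunctor of a smooth and proper $\bZ/2$-graded category $\cA$ over $k$. Then the characteristic polynomials of $\Phi$ on $HH_0(\cA)$ and on $HH_1(\cA)$ both have integer coefficients.
\end{theorem}

It also shows that symmetries act on Hochschild homology through a group of integer matrices.

\begin{corollary} (see Corollary~\ref{cor:aut})
The image of the group of $k[\beta^{\pm1}]$-linear autoequivalences of $\cA$ in the automorphism group of $HH_*(\cA)$ is isomorphic to a subgroup of $GL_q(\bZ)$ for some $q\leq d(\cA)^2$. In particular it is virtually torsion-free, and its solvable subgroups are polycyclic.
\end{corollary}

We end with some comments on earlier work. For admissible subcategories of derived categories of varieties, these results follow from the Hodge structure on topological $K$-theory; see Perry \cite[Proposition~5.4]{Perry}. The $p$-adic Hodge theory of general $\bZ$-graded categories has been developed by Petrov and Vologodsky \cite{PV}, by Matsumoto \cite{Matsumoto}, and in the recent preprint \cite{Periods}, which also treats bad reduction. For a $\bZ$-graded category with good reduction one obtains Breuil--Kisin modules, and boundedness of Hochschild homology is used to do so. A $\bZ/2$-graded category has no such bound, and our argument uses no Frobenius structure on $G(-)$.

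Several of our techniques have antecedents. Kaledin \cite{Kaledin} introduced Frobenius arguments into noncommutative Hodge theory, and Mathew \cite{Mathew} recast them in terms of $THH$. Our way of passing to the generic fibre in Section~\ref{sec:generic} is an elementary form of the refined trace invariants of Efimov and Scholze \cite{Efimov}, whose relation to overconvergence was studied by Meyer and Wagner \cite{MW}. The ring $\Lambda$ of Section~\ref{sec:local} is of the kind used by Cherbonnier and Colmez \cite{CC}, and Lemma~\ref{lem:fredholm} adapts the finiteness argument of Cartan--Serre and Kiehl \cite{Kiehl}. We compare trace maps using the uniqueness theorem of Blumberg, Gepner and Tabuada \cite{BGT}.

\subsection*{Notations}

A spectrum is \emph{even} if its odd homotopy groups vanish. We write $M/a$ for the cofibre of multiplication by $a$ on a module $M$. If $S$ is an even $E_\infty$-ring and $a\in\pi_0S$ is a nonzerodivisor on $\pi_*S$, then multiplication by $a$ is null on $S/a$, because $\pi_1(S/a)=0$. It is then null on $M/a$ for every $S$-module $M$; we use this without comment. Group actions are Borel actions unless we say otherwise. We call a natural transformation \emph{multiplicative} if it is a transformation of lax symmetric monoidal functors.

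\section{Background on linear categories}\label{sec:background}

For an $E_\infty$-ring $R$, let $\Cat_R$ be the symmetric monoidal $\infty$-category of small idempotent-complete stable $R$-linear $\infty$-categories. Tensor products and extensions of scalars are always idempotent-completed. We write $THH(R)$ for $THH(\Perf(R))$, and similarly for other invariants.

The functor $THH$ is symmetric monoidal from $\Cat_R$ to $THH(R)$-modules with $S^1$-action. The ring $THH(R)$ is the tensor $S^1\otimes R$ in $E_\infty$-rings. Hence any map from $R$ to an $E_\infty$-ring with $S^1$-action extends uniquely to an equivariant map on $THH(R)$ \cite[Proposition~IV.2.2]{NS}. We put
\[
HH(\cA/R)=THH(\cA)\otimes_{THH(R)}R,
\]
and $\ch$ denotes the composite of the Dennis trace $\tr\colon K(\cA)\to THH(\cA)$ with the map to $HH(\cA/R)$.

A category $\cA$ is smooth and proper if and only if it is dualizable in $\Cat_R$. Its dual is then $\cA^{\op}$, with evaluation $\ev\colon\cA^{\op}\otimes_R\cA\to\Perf(R)$ and with coevaluation given by the diagonal bimodule $\Delta\in\cA\otimes_R\cA^{\op}$. It follows that $HH(\cA/R)$ is a perfect $R$-module, dual to $HH(\cA^{\op}/R)$, with coevaluation $\ch(\Delta)$. We need two standard finiteness properties; see \cite{TV}, \cite[\S3]{AG}, \cite[\S11.4]{SAG} and \cite[\S2]{Mathew}.

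\begin{proposition}\label{prop:finite}
\hspace{1pt}
\begin{enumerate}
\item A smooth and proper $R$-linear category is of the form $\Perf(A)$, where $A$ is an $E_1$-$R$-algebra which is perfect as an $R$-module and is a retract of a finite cell algebra.
\item The $\infty$-category of smooth and proper $R$-linear categories commutes with filtered colimits in $R$.
\end{enumerate}
\end{proposition}

Recall also that a finite cell algebra is smooth. In particular, a module over it which is perfect over $R$ is perfect.

We will spread categories out over the sphere spectrum. Call a domain $A$ \emph{admissible} if it is given as an \'etale algebra over some $\bZ[s_1,\dots,s_q]$. This polynomial ring is $\pi_0$ of the free $E_\infty$-ring $\bS\{s_1,\dots,s_q\}$, so $A$ lifts uniquely to an \'etale algebra $\bS_A$ over the latter \cite[\S7.5]{HA}. Let
\[
R_A=\bS_A\{\beta\}[\beta^{-1}]
\]
be obtained by freely adjoining an invertible class of degree $2$. Since free $E_\infty$-algebras on even classes are polynomial in characteristic zero, $k[\beta^{\pm1}]$ is obtained from $k$ in the same way.

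\begin{lemma}\label{lem:even}
Let $R$ be $R_A$ or $k[\beta^{\pm1}]$, and let $S$ be an even $E_\infty$-ring.
\begin{enumerate}
\item Homotopy classes of $E_\infty$-maps $R\to S$ correspond to pairs consisting of a ring map from $A$, respectively $k$, to $\pi_0S$ and an invertible element of $\pi_2S$.
\item Every $E_\infty$-map $g\colon THH(R)\to S$ is homotopic to the composite of the augmentation $THH(R)\to R$ with the restriction of $g$ to $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $k$ is ind-\'etale over a rational polynomial ring. So in both cases the universal properties of free and of \'etale algebras give a map with discrete fibres from $\Map(R,S)$ to a product of copies of $\Omega^\infty S$ and $\Omega^{\infty+2}S$. The components of this product are simply connected, since $S$ is even. This gives (1), and shows that the components of $\Map(R,S)$ are simply connected. Now (2) follows because $\Map(THH(R),S)$ is the free loop space of $\Map(R,S)$.
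\end{proof}

A choice of homotopy in (2) gives a symmetric monoidal equivalence
\begin{equation}\label{eq:even}
THH(\cA)\otimes_{THH(R)}S\simeq HH(\cA/R)\otimes_RS,\qquad \cA\in\Cat_R,
\end{equation}
compatible with the maps from $THH(\cA)$. In particular, any $THH(R)$-linear map from $THH(\cA)$ to an $S$-module factors through $HH(\cA/R)$.

\begin{lemma}\label{lem:spread}
Let $\cA$ be a smooth and proper $\bZ/2$-graded category over $k$. Suppose given a homogeneous basis of $HH_*(\cA)$, finitely many classes in $K_*(\cA)$, finitely many endofunctors, and a finite subset of $k$. Then there are an admissible subring $A\subset k$ containing this subset and a smooth and proper $R_A$-linear category $\cA_A$ such that:
\begin{enumerate}
\item $\cA_A\otimes_{R_A}k[\beta^{\pm1}]\simeq\cA$, and the basis, the classes and the endofunctors descend to $\cA_A$;
\item $HH(\cA_A/R_A)$ is free on the descended basis;
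\item in this basis, the Chern characters of the classes and the maps induced by the endofunctors have coordinates in $A[\beta^{\pm1}]$, equal to their coordinates over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $k[\beta^{\pm1}]$ is the filtered colimit of the rings $k_0[\beta^{\pm1}]$ with $k_0$ finitely generated. Each $k_0[\beta^{\pm1}]$ is the filtered colimit of the $R_A$, where $A$ runs through the localizations at one element of a fixed admissible ring with fraction field $k_0$. Apply Proposition~\ref{prop:finite}(2) to these two colimits. The remaining assertions hold at a finite stage because $K$ and $HH$ preserve filtered colimits, and because a perfect module which vanishes in the colimit vanishes at a finite stage.
\end{proof}

\section{Background on trace and Frobenius maps}\label{sec:trace}

We recall the universal property of $K$-theory in its multiplicative form.

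\begin{theorem}[{\cite[Corollaries 1.6 and 1.7]{BGT}}]\label{thm:bgt}
Let $\Psi$ be a lax symmetric monoidal localizing invariant of small stable $\infty$-categories, with values in spectra, which preserves filtered colimits. Then the space of multiplicative transformations $K\to\Psi$ is contractible.
\end{theorem}

For $\Psi=THH$ the unique transformation is $\tr$. For any closed subgroup $H\subset S^1$, the space of multiplicative transformations $K\to THH^{hH}$ is the space of homotopy fixed points of a contractible space, and so it is contractible as well.

Fix a prime $p$. Let $\lambda_j$ be the one-dimensional complex representation of $S^1$ of weight $p^j$. For $j\geq1$, the \emph{proper Tate construction} of a spectrum $X$ with $S^1$-action is
\[
X^{\tau C_{p^j}}=\colim_m\,(S^{m\lambda_{j-1}}\otimes X)^{hC_{p^j}}.
\]
It is the geometric fixed point spectrum of the Borel-complete genuine $C_{p^j}$-spectrum defined by $X$. It is lax symmetric monoidal, and for $j=1$ it is $X^{tC_p}$.

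Recall that $THH$ lifts to a lax symmetric monoidal functor to genuine cyclotomic spectra, and that the genuine fixed points $THH^{C_{p^j}}$ form a localizing invariant which preserves filtered colimits; see \cite{BM}, \cite[\S6]{BGT} and \cite[Chapter~III]{NS}. The geometric $C_{p^j}$-fixed points of $THH$ are $THH$ itself. Passing to Borel completions therefore gives a commutative square of multiplicative transformations
\begin{equation}\label{eq:square}
\begin{CD}
THH^{C_{p^j}} @>>> THH^{hC_{p^j}}\\
@VVV @VVV\\
THH @>{\psi_j}>> THH^{\tau C_{p^j}}.
\end{CD}
\end{equation}
The map $\psi_1$ is the cyclotomic Frobenius. For a commutative ring $A$, the composite
\begin{equation}\label{eq:tatefrob}
A\longrightarrow THH(A)\stackrel{\psi_1}{\longrightarrow}THH(A)^{tC_p}\longrightarrow A^{tC_p}
\end{equation}
induces $a\mapsto a^p$ on $\pi_0$ \cite[Example~IV.1.2 and Corollary~IV.2.4]{NS}.

\begin{proposition}\label{prop:fixed}
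The transformation $\psi_j\circ\tr$ is homotopic to the canonical composite $K\to THH^{hS^1}\to THH^{hC_{p^j}}\to THH^{\tau C_{p^j}}$.
\end{proposition}

\begin{proof}
Theorem~\ref{thm:bgt} gives a multiplicative transformation from $K$ to the upper left corner of \eqref{eq:square}. By uniqueness, its composite to $THH$ is $\tr$, and its composite to $THH^{hC_{p^j}}$ is the one which factors through $THH^{hS^1}$.
\end{proof}

\section{A twisted circle action on Hochschild homology}\label{sec:twisted}

In this section we construct the invariant $G(-)$ and relate it to Hochschild homology.

\begin{notation}\label{not:local}
Let $F$ be a finite extension of $\bQ_p$, with ring of integers $\cO$, residue field $\kappa$ and uniformizer $\pi$. Let $\fS=W(\kappa)[[z]]$, with the Frobenius $\varphi$ satisfying $\varphi(z)=z^p$. Let $f_0\in\fS$ be the Eisenstein polynomial of $\pi$, of degree $e$, and put $f_j=\varphi^j(f_0)$. Then
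\begin{equation}\label{eq:eisenstein}
f_j=z^{ep^j}+pU_j,\qquad U_j\in\fS^\times .
\end{equation}
Thus $\cO_j=\fS/f_j$ is a discrete valuation ring with uniformizer $z$ and residue field $\kappa$. We write $F_j$ for its fraction field. Valuations are normalized by $v(p)=1$, so that $z\in\cO_j$ has valuation $\epsilon_j=1/(ep^j)$.
\end{notation}

Let $T^+=THH(\cO/\bS[z];\bZ_p)$, where $z$ maps to $\pi$. Bhatt, Morrow and Scholze \cite[\S11, Proposition~11.10]{BMS} show that $T^+$ is a cyclotomic $E_\infty$-algebra over $THH(\cO)$, with
\[
\pi_*T^+=\cO[u],\qquad \pi_*(T^+)^{hS^1}=\fS[u,t]/(ut-f_0),\qquad \pi_*(T^+)^{tS^1}=\fS[t^{\pm1}].
\]
Here $|u|=2$ and $|t|=-2$. The canonical map from the second ring to the third is $\fS[t]$-linear. The Frobenius between them is $\varphi$-linear and sends $t$ to $f_1t$.

\begin{lemma}\label{lem:euler}
Put $e_j=f_1\cdots f_j\,t$. For every $T^+$-module $X$ with $S^1$-action, the module $X^{hS^1}$ is $t$-complete, and there are natural equivalences
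\[
X^{hS^1}/t\simeq X,\qquad (X^{hS^1}/e_j)[e_{j-1}^{-1}]\simeq X^{\tau C_{p^j}}\quad(j\geq1).
\]
\end{lemma}

\begin{proof}
The homotopy fixed point spectral sequence of $S^{\lambda_j}\otimes T^+$ degenerates by evenness. So there is an equivariant Thom equivalence $S^{\lambda_j}\otimes T^+\simeq\Sigma^2T^+$, and an Euler class $e_j'\in\pi_{-2}(T^+)^{hS^1}$ which is well defined up to a unit. The cofibre sequence $(S^1/C_{p^j})_+\to S^0\to S^{\lambda_j}$ gives $X^{hC_{p^j}}\simeq X^{hS^1}/e'_j$. The unit spheres of the $m\lambda_0$ exhaust $ES^1$, so $X^{hS^1}$ is $e_0'$-complete. This proves the lemma with $e_j'$ in place of $e_j$.

Since $\pi_{-2}T^+=0$, the class $e_0'$ is a unit multiple of $t$. The Frobenius $T^+\to(T^+)^{tC_p}$ is equivariant for the isomorphism $S^1\cong S^1/C_p$, so it takes $e_j'$ to a unit multiple of the canonical image of $e'_{j+1}$. By induction $e_j'$ is a unit multiple of $e_j$.
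\end{proof}

\begin{definition}
Let $T=T^+[u^{-1}]$, an $E_\infty$-ring with $S^1$-action, and let $B$ be its underlying $E_\infty$-$\cO$-algebra. The identity $B\to T$ extends to an equivariant map $THH(B)\to T$. For $\cD\in\Cat_B$ and $j\geq1$ we put
\[
T(\cD)=\bigl(THH(\cD)\otimes_{THH(B)}T\bigr)^\wedge_p,\qquad
G(\cD)=T(\cD)^{hS^1},\qquad
V_j(\cD)=T(\cD)^{\tau C_{p^j}}.
\]
We write $G$ and $V_j$ for the values at $\Perf(B)$.
\end{definition}

We have $\pi_*B=\cO[u^{\pm1}]$. Hence $B[1/p]\simeq F[\beta^{\pm1}]$, where $\beta$ may be taken to be any nonzero multiple of $u$. The generic fibre $\cD[1/p]$ of a $B$-linear category is thus a $\bZ/2$-graded category over $F$. The ring $(T^+)^{hS^1}[u^{-1}]$ is $t$-complete and its reduction modulo $t$ is $T$, so it agrees with $G$. By Lemma~\ref{lem:euler},
\[
\pi_*G=\fS[u^{\pm1}],\qquad \pi_*V_j=F_j[u^{\pm1}],
\]
and
\begin{equation}\label{eq:fibres}
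G(\cD)/f_0\simeq T(\cD),\qquad V_j(\cD)\simeq G(\cD)\otimes_GV_j\simeq (G(\cD)/f_j)[z^{-1}].
\end{equation}
We call a class in $\pi_*V_j(\cD)$ \emph{integral} if it comes from $\pi_*(G(\cD)/f_j)$. A $G$-module is called \emph{complete} if it is $(p,z)$-complete, and $\hotimes$ is the completed tensor product over $G$.

\begin{proposition}\label{prop:monoidal}
The functor $G(-)$ is a symmetric monoidal functor from $\Cat_B$ to complete $G$-modules.
\end{proposition}

\begin{proof}
The functor is lax symmetric monoidal. Its values are complete for $(p,f_0)$, hence for $(p,z)$. We may therefore test the K\"unneth map modulo $(p,f_0)$, where it becomes the K\"unneth equivalence for $T(-)/p$.
\end{proof}

We continue to write $\psi_j$ for the composite $THH(\cD)\to THH(\cD)^{\tau C_{p^j}}\to V_j(\cD)$. Its target is rational, so it factors through $THH(\cD)\otimes\bQ\simeq THH(\cD[1/p])$. The ring $V_j$ is even, so by \eqref{eq:even} it factors further through a multiplicative transformation
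\[
\overline{\psi}_j\colon HH\bigl(\cD[1/p]\,/\,B[1/p]\bigr)\longrightarrow V_j(\cD).
\]
We fix such a factorization for each $j$. For $x\in K_n(\cD[1/p])$ we define
\[
\ch_j(x)=\overline{\psi}_j(\ch x)=\psi_j(\tr x)\in\pi_nV_j(\cD).
\]
If $x$ comes from $K_n(\cD)$, then Proposition~\ref{prop:fixed} shows that $\ch_j(x)$ is the image of the trace of $x$ in $\pi_nG(\cD)$.

The map $\overline{\psi}_j$ is linear over the ring map $B[1/p]\to V_j$ induced by $\psi_j$. We need this ring map only for $j=1$.

\begin{lemma}\label{lem:sigma}
Let $\sigma\colon F\to F_1$ be the map induced by $\psi_1$ on $\pi_0$. For $a\in\cO$ we have $\sigma(a)\in\cO_1$, and the image of $\sigma(a)$ in $\kappa$ is the $p$th power of the image of $a$.
\end{lemma}

\begin{proof}
The restriction of $THH(B)\to T$ to $THH(\cO)$ is the canonical map, which factors through $T^+$. Hence $\sigma(a)$ lies in $\pi_0(T^+)^{tC_p}=\cO_1$. The reduction $\cO_1\to\kappa$ is induced by the equivariant map $T^+\to\cO\to\kappa$. Now use \eqref{eq:tatefrob}.
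\end{proof}

\section{Chern characters of the generic fibre}\label{sec:generic}

A class on $\cD[1/p]$ need not extend to $\cD$. We show that $\ch_j(x)$ is nevertheless integral up to an error which tends to zero as $j$ grows. The input is that $K(\bZ/p^c)$ is $K(h)$-acyclic for all $1\leq h<\infty$. For $h=1$ this is a theorem of Bhatt, Clausen and Mathew \cite{BCM}, and for $h\geq2$ it is a theorem of Mitchell \cite{Mitchell}.

\begin{lemma}\label{lem:nilpotent}
Let $B_c=B\otimes_\bZ\bZ/p^c$. There are an integer $N=N(c)$ and an element $\alpha\in\pi_0G(B_c)$ such that $z^N=p\alpha$.
\end{lemma}

\begin{proof}
Choose a $p$-typical complex orientation of the even ring $G$. The equivariant map $G\to T$, with trivial action on the source, induces a ring map $G^{BS^1}\to G$. It takes the $p$-series, which is the Euler class of $\lambda_1$, to a unit multiple of $f_0f_1u^{-1}$. So the $p$-series is nonzero modulo $p$, and some $v_h$ with $h\geq1$ is nonzero in $\pi_*G/p=\kappa[[z]][u^{\pm1}]$.

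It follows that $v_h$ acts invertibly on $Y=(G(B_c)/p)[z^{-1}]$. Thus $Y$ is a homotopy module over $v_h^{-1}BP$, and so is local with respect to $K(0)\vee\dots\vee K(h)$ \cite[Theorem~2.1]{Ravenel}. But $Y$ is rationally trivial, and the multiplicative trace makes it a module over $K(\bZ/p^c)$. Hence $Y=0$, and a power of $z$ vanishes in $\pi_0G(B_c)/p$.
\end{proof}

Let $\cK_c$ be the bounded derived $\infty$-category of finite $\bZ/p^c$-modules. It is linear over $\bZ/p^c$, and restriction of scalars gives $\bZ$-linear functors $\cK_c\to\cK_{c+1}\to\Perf(\bZ)$. The colimit of the $\cK_c$ is the category of $p$-power torsion perfect complexes. Indeed, all these categories are generated by $\bZ/p$, and the colimit of the groups $\mathrm{Ext}^i_{\bZ/p^c}(\bZ/p,\bZ/p)$ is $\mathrm{Ext}^i_{\bZ}(\bZ/p,\bZ/p)$. For a functor $\Psi$ from $\Cat_B$ to spectra, put
\[
\Psi_c(\cD)=\cofib\bigl(\Psi(\cD\otimes_\bZ\cK_c)\longrightarrow\Psi(\cD)\bigr).
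\]
The localization sequence gives
\begin{equation}\label{eq:colim}
K(\cD[1/p])\simeq\colim_cK_c(\cD);
\end{equation}
in this formula and in the next proof, $K_c$ is the cofibre just defined. By Proposition~\ref{prop:monoidal} we have $G_c(\cD)\simeq G(\cD)\hotimes G_c$, where $G_c=G_c(\Perf(B))$.

The ring $V_j(B_c)$ is rational and receives the ring map $\psi_j$ from $THH(B_c)$, in which $p^c=0$. So it vanishes, as does its module $V_j(\cD\otimes_\bZ\cK_c)$. We obtain
\[
G_c(\cD)\otimes_GV_j\simeq V_j(\cD).
\]

\begin{proposition}\label{prop:almost}
Let $\cD\in\Cat_B$ and $x\in K_n(\cD[1/p])$. For all sufficiently large $c$ there is a class $\widetilde x\in\pi_nG_c(\cD)$ whose image in $\pi_nV_j(\cD)$ is $\ch_j(x)$ for every $j\geq1$. For such a $c$ and $N=N(c)$, the class $z^N\ch_j(x)$ is integral whenever $ep^j>N$.
\end{proposition}

\begin{proof}
Lift $x$ to $\pi_nK_c(\cD)$ using \eqref{eq:colim}, and let $\widetilde x$ be the trace of the lift. By Proposition~\ref{prop:fixed}, the natural transformations $K\to G(-)\to V_j(-)$ and $\psi_j\circ\tr$ are homotopic. They therefore induce the same map on cofibres $K_c(\cD)\to V_j(\cD)$. This proves the first assertion.

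By \eqref{eq:eisenstein} and Lemma~\ref{lem:nilpotent}, in $\pi_0G(B_c)$ we have
\[
z^N\bigl(1+U_j^{-1}z^{ep^j-N}\alpha\bigr)=U_j^{-1}f_j\alpha .
\]
The bracket is a unit, because $G(B_c)$ is $z$-complete. So $z^N$ is a multiple of $f_j$ in this ring, and it annihilates $\pi_*(G(\cD\otimes_\bZ\cK_c)/f_j)$. Hence the image of $z^N\widetilde x$ in $\pi_n(G_c(\cD)/f_j)$ lifts to $\pi_n(G(\cD)/f_j)$.
\end{proof}

We now restate this as a numerical estimate which allows extensions of the ground field.

\begin{definition}
An \emph{integral functional} of level $j$ and degree $n$ on $\cD$ is a $G$-linear map $\ell\colon G(\cD)\to\Sigma^nG/f_j$. It induces a $V_j$-linear map $V_j(\cD)\to\Sigma^nV_j$, and so a map $\ell\colon\pi_nV_j(\cD)\to F_j$.
\end{definition}

\begin{proposition}\label{prop:estimate}
Let $C/F$ be a complete algebraically closed extension. Let $x_1,\dots,x_r\in K_n(\cD[1/p])$ and $y\in K_n(\cD\otimes_\cO C)$, and suppose that
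\[
\ch(y)=\sum_ic_i\ch(x_i)\in HH_n(\cD\otimes_\cO C),\qquad c_i\in\bQ.
\]
Then there is an integer $N_y$ such that, for all large $j$ and every integral functional $\ell$ of level $j$ and degree $n$,
\[
v\Bigl(\sum_ic_i\,\ell(\ch_jx_i)\Bigr)\geq-N_y\,\epsilon_j .
\]
\end{proposition}

\begin{proof}
Choose compatible $p$-power roots of $\pi$ in $\cO_C$. By \cite[\S11, Corollary~11.8]{BMS} they give a map
\[
T^+\longrightarrow THH(\cO_C/\bS[z^{1/p^\infty}];\bZ_p)\simeq THH(\cO_C;\bZ_p)
\]
of cyclotomic $E_\infty$-algebras over $THH(\cO)$, which is $\cO[u]\to\cO_C[u]$ on homotopy groups. Put $T_C=THH(\cO_C;\bZ_p)[u^{-1}]$ and $G_C=T_C^{hS^1}$. By \cite[Proposition~6.2]{BMS} we have $\pi_*G_C=A_{\inf}[u^{\pm1}]$. The map $\fS\to A_{\inf}$ commutes with Frobenius and sends $f_0$ to a generator of the kernel of $A_{\inf}\to\cO_C$. As the Frobenius of $A_{\inf}$ is bijective, $A_{\inf}/f_j\cong\cO_C$. The resulting map $\cO_j\to\cO_C$ preserves $v$. The $E_\infty$-ring $V_{j,C}=G_C\otimes_GV_j$ has homotopy $C[u^{\pm1}]$.

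Let $B'=B\otimes_\cO\cO_C$. Then $T(B')$ is the $p$-completion of $THH(\cO_C)\otimes_{THH(\cO)}T$, so it maps to $T_C$. This gives a map of $G$-algebras $G(B')\to G_C$. The functional $\ell$ therefore induces a $G(B')$-linear map
\[
G(\cD\otimes_\cO\cO_C)\simeq G(\cD)\hotimes G(B')\longrightarrow\Sigma^nG_C/f_j,
\]
and hence a $V_j(B')$-linear map $\ell_C\colon V_j(\cD\otimes_\cO\cO_C)\to\Sigma^nV_{j,C}$ extending $\ell$. It takes integral classes of degree $n$ into $\cO_C$, because $\pi_0(G_C/f_j\otimes_GG/f_j)=\cO_C$. Apply Proposition~\ref{prop:almost} to the $B$-linear category $\cD\otimes_\cO\cO_C$ and the class $y$. We get an $N_y$, independent of $j$ and $\ell$, with $v(\ell_C(\ch_jy))\geq-N_y\epsilon_j$ for all large $j$.

Finally, the map $\ell_C\circ\psi_j\colon THH(\cD\otimes_\cO C)\to\Sigma^nV_{j,C}$ is linear over an $E_\infty$-map $THH(C[\beta^{\pm1}])\to V_{j,C}$ with even target. By \eqref{eq:even} it factors through Hochschild homology relative to $C[\beta^{\pm1}]$. Thus $\ell_C(\ch_jy)=\sum_ic_i\,\ell(\ch_jx_i)$.
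\end{proof}

\section{Bounding denominators at a fixed prime}\label{sec:local}

To use Proposition~\ref{prop:estimate} we need integral functionals which separate the $x_i$, with a loss that stays bounded as $j$ grows. We find them as the specializations of a single analytic family. Throughout this section $\cA$ is a smooth and proper category over $B[1/p]\simeq F[\beta^{\pm1}]$.

\subsection*{Integral models}

We do not need a smooth and proper model of $\cA$. It is enough that the evaluation pairing be integral.

\begin{lemma}\label{lem:model}
There are categories $\cD,\cD'\in\Cat_B$, functors $\cA\to\cD[1/p]$ and $\cA^{\op}\to\cD'[1/p]$, and a functor $\ev\colon\cD'\otimes_B\cD\to\Perf(B)$ whose generic fibre restricts to the evaluation of $\cA$.
\end{lemma}

\begin{proof}
Let $Q$ be an $E_1$-$B$-algebra. We first note that every map from a finite cell $B[1/p]$-algebra to $Q[1/p]$ is the generic fibre of a map $A_1\to Q$ from a finite cell $B$-algebra. This follows by induction on the cells. Given $A_1\to Q$, a further cell over $Q[1/p]$ is specified by an element of $\pi_*\fib(A_1\to Q)[1/p]$. Multiplying this element by a power of $p$ makes it integral, and does not change the result of attaching the cell on the generic fibre.

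By Proposition~\ref{prop:finite}, $\cA\simeq\Perf(A)$ and there is a retraction $A\to\widetilde A\to A$ with $\widetilde A$ a finite cell algebra. Regard $A$ as an $\widetilde A$-bimodule, and choose a finite free $B$-module $L$ with $L[1/p]\simeq A$. The left action $\widetilde A\to\End_B(L)[1/p]$ comes from a map $A_1\to\End_B(L)$ with $A_1$ a finite cell algebra. Then $L$ is perfect over $A_1$, so the right action is a map $\widetilde A^{\op}\to\End_{A_1}(L)[1/p]$. This comes from a map $A_2\to\End_{A_1}(L)$. Take $\cD=\Perf(A_1)$ and $\cD'=\Perf(A_2)$, and let $\ev$ be the tensor product with the $A_2\otimes_BA_1$-module $L$. The two remaining functors are extension of scalars along $A\to\widetilde A$.
\end{proof}

We fix such a model, and use the same names for classes on $\cA$ and for their images on $\cD[1/p]$. Let $x_1,\dots,x_r\in K_n(\cA)$ have linearly independent Chern characters. Choose $c$ so large that Proposition~\ref{prop:almost} provides classes
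\[
\widetilde x_i\in\pi_n\bigl(G(\cD)\hotimes G_c\bigr),\qquad
\widetilde\Delta\in\pi_0\bigl(G(\cD)\hotimes G_c(\cD')\bigr),
\]
and put $N=N(c)$. Contracting with these classes by means of $\ev$ gives $G$-linear maps
\[
\xi_i\colon\Sigma^nG(\cD')\longrightarrow G_c,\qquad \tau\colon G(\cD')\longrightarrow G_c(\cD').
\]
Let $\iota\colon G(\cD')\to G_c(\cD')$ be the canonical map. After tensoring with $V_j$, the map $\iota$ becomes the identity, $\xi_i$ becomes the pairing with $\ch_j(x_i)$, and $\tau$ becomes the contraction $\tau_j$ with $\ch_j(\Delta)$. Now $\ch(\Delta)$ is the coevaluation of $HH(\cA)$ and $\overline\psi_j$ is multiplicative. Hence for $\eta\in HH_*(\cA^{\op})$ we have
\begin{equation}\label{eq:transport}
\tau_j(\overline\psi_j\eta)=\overline\psi_j\eta,\qquad
\xi_i(\overline\psi_j\eta)=\overline\psi_j\langle\eta,\ch x_i\rangle .
\end{equation}

\subsection*{Analytic families near the boundary}

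Let $\hG$ be the completion of the $E_\infty$-ring $G[w]=G\otimes\Sigma^\infty_+\mathbb N$. Its homotopy ring is $\fS\langle w\rangle[u^{\pm1}]$, where $\fS\langle w\rangle$ is the $(p,z)$-adic completion of $\fS[w]$. This ring is noetherian. Put
\[
\rho=p-z^{N+1}w,\qquad \Lambda=\fS\langle w\rangle/\rho,\qquad Y_\Lambda=Y\hotimes(\hG/\rho)
\]
for a complete $G$-module $Y$. We regard $Y_\Lambda$ as a $\hG$-module; no ring structure on $\hG/\rho$ will be needed.

From now on we only consider $j$ with $ep^j>N+1$. Let $w_j=-U_j^{-1}z^{ep^j-N-1}\in\fS$. Substituting $w_j$ for $w$ in $\rho$ gives $U_j^{-1}f_j$. Hence $\hG/(\rho,w-w_j)\simeq G/f_j$, and there are natural equivalences
\begin{equation}\label{eq:special}
Y_\Lambda/(w-w_j)\simeq Y/f_j .
\end{equation}
We write $b\mapsto b(j)$ for the resulting specialization maps on homotopy groups. In particular we have ring maps $\Lambda\to\cO_j$ and $\Lambda[z^{-1}]\to F_j$.

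\begin{lemma}\label{lem:limit}
Let $g\in\Lambda[z^{-1}]$, and suppose that $g(j_0)\neq0$ for some $j_0$. Then $v(g(j))$ converges to an integer $m\geq0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Since $\epsilon_j\to0$, we may assume $g\in\Lambda$. We have $v(w(j))=1-(N+1)\epsilon_j$, which is positive and tends to $1$. As $g(j_0)\neq0$, the element $g$ is not divisible by every power of $w$. Write $g=w^mg'$ with $g'\notin w\Lambda$. Since $\Lambda/w=\kappa[[z]]$, we have $g'=z^sU+wg''$ for some $s\geq0$, $U\in\fS^\times$ and $g''\in\Lambda$. Thus $v(g'(j))=s\epsilon_j$ for large $j$, and $v(g(j))\to m$.
\end{proof}

\begin{lemma}\label{lem:isogeny}
For every $B$-linear category $\mathcal E$, multiplication by $z^N$ is null on the fibre of $G(\mathcal E)_\Lambda\to G_c(\mathcal E)_\Lambda$. In particular this map is an equivalence after inverting $z$.
\end{lemma}

\begin{proof}
The fibre is the reduction modulo $\rho$ of a module over $G(B_c)\hotimes\hG$. In $\pi_0$ of this ring, Lemma~\ref{lem:nilpotent} gives $z^N(1-zw\alpha)=\rho\alpha$. So $z^N$ is a multiple of $\rho$.
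\end{proof}

Put $M=G(\cD')_\Lambda$ and $M_c=G_c(\cD')_\Lambda$, and write $\iota,\tau\colon M\to M_c$ for the induced maps.

\begin{lemma}\label{lem:fredholm}
Let $Z=\fib(\iota-\tau\colon M\to M_c)[z^{-1}]$. Then $\pi_*Z$ is a finitely generated module over $\pi_*\hG[z^{-1}]$.
\end{lemma}

\begin{proof}
We first show that the composite of $\tau$ with $M_c\to M_c/z^{N+1}$ factors through a perfect $\hG$-module. The perfect module $\hG/(\rho,z^{N+1})$ vanishes after inverting $p$, so some $p^a$ is null on it. Hence the map $M_c/z^{N+1}\to M_c/(z^{N+1},p^a)$ has a retraction. Let $Y=G_c(\cD')/(z^{N+1},p^a)$. Then $G(\cD)\otimes_GY$ is already complete, and $G(\cD)$ is a filtered colimit of perfect $G$-modules. So the image of $\widetilde\Delta$ in $\pi_0(G(\cD)\otimes_GY)$ lifts to $P\otimes_GY$ for some map $P\to G(\cD)$ with $P$ perfect. Therefore the map $G(\cD')\to Y$ induced by $\tau$ factors through the dual $P^\vee$. Applying $(-)_\Lambda$ and the retraction gives the required factorization, through $Q=(P^\vee)_\Lambda$.

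Let $i\colon M'\to M$ be the fibre of $M\to Q$. Then $\tau i\simeq z^{N+1}\gamma$ for some $\gamma\colon M'\to M_c$. By Lemma~\ref{lem:isogeny} there is a map $s\colon M_c\to M$ with $s\iota\simeq z^N$. Put $\theta=i-z\,s\gamma\colon M'\to M$, so that
\[
s(\iota-\tau)i\simeq z^N\theta .
\]
Modulo $z$ the maps $\theta$ and $i$ agree. Hence $\fib(\theta)/z\simeq\Sigma^{-1}Q/z$, whose homotopy is finitely generated over the noetherian ring $\pi_*\hG$. So is its submodule $(\pi_*\fib\theta)/z$. The modules $M$ and $M'$ are $z$-complete, so the derived Nakayama lemma shows that $\pi_*\fib(\theta)$ is finitely generated.

After inverting $z$ the map $s$ is an equivalence. We obtain a fibre sequence
\[
\Sigma^{-1}Q[z^{-1}]\longrightarrow\fib(\theta)[z^{-1}]\longrightarrow Z,
\]
and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:lift}
For all but finitely many $j$, every class $\overline\psi_j\eta$ with $\eta\in HH_*(\cA^{\op})$ is the specialization $b(j)$ of a class $b\in\pi_*M[z^{-1}]$.
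\end{proposition}

\begin{proof}
For $j\neq j'$, the difference $w_j-w_{j'}$ is a unit in $\fS[z^{-1}]$. So each associated prime of $\pi_*Z$ contains at most one of the elements $w-w_j$. By Lemma~\ref{lem:fredholm} there are finitely many associated primes. Hence, for all but finitely many $j$, the element $w-w_j$ is a nonzerodivisor on $\pi_*Z$, and $\pi_*Z\to\pi_*(Z/(w-w_j))$ is surjective. By \eqref{eq:fibres} and \eqref{eq:special}, $Z/(w-w_j)$ is the fibre of $1-\tau_j$ on $V_j(\cD')$. Its homotopy surjects onto the kernel of $1-\tau_j$, which contains $\overline\psi_j\eta$ by \eqref{eq:transport}.
\end{proof}

We can now prove the local bound.

\begin{theorem}\label{thm:local}
Let $\cA$ be a smooth and proper $\bZ/2$-graded category over $F$, and let $x_1,\dots,x_r\in K_n(\cA)$ have linearly independent Chern characters. There is an integer $m\geq0$ such that $v(c_i)\geq-m$ whenever $C/F$ is complete and algebraically closed, $y\in K_n(\cA\otimes_FC)$, and $\ch(y)=\sum c_i\ch(x_i)$ with $c_i\in\bQ$.
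\end{theorem}

\begin{proof}
Choose $\eta_1,\dots,\eta_r\in HH_{-n}(\cA^{\op})$ with $\langle\eta_a,\ch x_i\rangle=\delta_{ia}$. By Proposition~\ref{prop:lift} there are a level $j_0$, an integer $s$, and classes $b_1,\dots,b_r\in\pi_{-n}M$ with $b_a(j_0)=z^s\overline\psi_{j_0}\eta_a$. Lemma~\ref{lem:isogeny} identifies $\pi_0(G_c)_\Lambda[z^{-1}]$ with $\Lambda[z^{-1}]$, so we may define
\[
g_{ia}=\xi_i(b_a)\in\Lambda[z^{-1}],\qquad g=\det(g_{ia}).
\]
By \eqref{eq:transport}, $g(j_0)=z^{rs}\neq0$. Let $m=\lim_jv(g(j))$, which exists by Lemma~\ref{lem:limit}. It does not depend on $C$ or on $y$.

For every $j$, pairing with $b_a(j)\in\pi_{-n}(G(\cD')/f_j)$ is an integral functional of level $j$ and degree $n$ on $\cD$. Its value on $\ch_j(x_i)$ is $g_{ia}(j)$. So for $y$ as in the statement, Proposition~\ref{prop:estimate} gives
\[
v\Bigl(\sum_ic_i\,g_{ia}(j)\Bigr)\geq-N_y\epsilon_j\qquad(1\leq a\leq r)
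\]
for all large $j$. Choose $s'\geq0$ with $z^{s'}g_{ia}\in\Lambda$ for all $i$ and $a$. By Cramer's rule,
\[
v(c_i)+v(g(j))\geq-\bigl(N_y+(r-1)s'\bigr)\epsilon_j .
\]
Letting $j\to\infty$ gives $v(c_i)\geq-m$.
\end{proof}

\section{Primes of good reduction}\label{sec:good}

At almost all primes we need the bound of Theorem~\ref{thm:local} with $m=0$. Let $A$ be an admissible ring, and let $\cA_A$ be a smooth and proper $R_A$-linear category such that $HH(\cA_A/R_A)$ is free of rank $d$. Suppose given a ring map $A\to\cO$ and a unit $a\in\cO^\times$. By Lemma~\ref{lem:even} they determine a map $R_A\to B$ with $\beta\mapsto au$. Put
\[
\cD=\cA_A\otimes_{R_A}B,\qquad L_j=\pi_*(G(\cD)/f_j).
\]

\begin{proposition}\label{prop:good}
For every $j\geq1$, the graded $\cO_j[u^{\pm1}]$-module $L_j$ is free of rank $d$. There are isomorphisms
\begin{align}
L_j/z&\cong HH_*(\cA_A/R_A)\otimes_{\pi_*R_A}\kappa[u^{\pm1}],\label{eq:closed}\\
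L_j[z^{-1}]&\cong HH_*(\cD[1/p])\otimes_{\pi_*B[1/p],\,\psi_j}F_j[u^{\pm1}],\label{eq:open}
\end{align}
the second of which is induced by $\overline\psi_j$. Both commute with endofunctors of $\cA_A$, and both match the trace of a class in $K_*(\cA_A)$ with its Chern character.
\end{proposition}

\begin{proof}
Apply \eqref{eq:even} to the map $THH(R_A)\to THH(B)\to T$. Forgetting the circle action, we find $T(\cD)\simeq HH(\cA_A/R_A)\otimes_{R_A}B$. Modulo $z$, both $f_j$ and $f_0$ are unit multiples of $p$. Therefore
\[
G(\cD)/(f_j,z)\simeq G(\cD)/(f_0,z)\simeq T(\cD)/\pi .
\]
The homotopy $H$ of this module is the right side of \eqref{eq:closed}, and it has rank $d$ over $\kappa[u^{\pm1}]$. The module $L_j/z$ injects into $H$, and the cokernel is a shift of the kernel of $z$ on $L_j$. In particular $L_j$ is generated by at most $d$ elements, by completeness.

The category $\cD$ has an evaluation pairing with $\cD^{\op}$, and $\overline\psi_j$ preserves it. On the Hochschild homology of the generic fibre this pairing is perfect. So $\overline\psi_j$ takes a basis of $HH_*(\cD[1/p])$ to $d$ linearly independent elements of $L_j[z^{-1}]$. It follows that $L_j$ is free of rank $d$, and that \eqref{eq:closed} and \eqref{eq:open} hold. The compatibilities follow from naturality and Proposition~\ref{prop:fixed}.
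\end{proof}

\begin{corollary}\label{cor:good}
Suppose that the Chern characters of $x_1,\dots,x_r\in K_n(\cA_A)$ are part of a basis of $HH(\cA_A/R_A)$. Then Theorem~\ref{thm:local} holds for $\cD[1/p]$ and these classes with $m=0$.
\end{corollary}

\begin{proof}
By \eqref{eq:closed}, the traces of the $x_i$ are part of a homogeneous basis of $L_j$. Such a basis identifies the $G$-module $G(\cD)/f_j$ with a sum of shifts of $G/f_j$. Composing $G(\cD)\to G(\cD)/f_j$ with the projections, we get integral functionals $\ell_1,\dots,\ell_r$ with $\ell_{i'}(\ch_jx_i)=\delta_{ii'}$. Proposition~\ref{prop:estimate} gives $v(c_i)\geq-N_y\epsilon_j$ for all large $j$, so $v(c_i)\geq0$.
\end{proof}

\section{Finiteness results}\label{sec:results}

We now let the prime vary. Throughout this section, $\cA$ is a smooth and proper $\bZ/2$-graded category over a field $k$ of characteristic zero. We detect rational numbers by the following form of a theorem of Kronecker.

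\begin{lemma}\label{lem:kronecker}
Let $A$ be a finitely generated domain of characteristic zero and let $\mu\in A$. If the image of $\mu$ in $A/\mathfrak n$ lies in the prime field for every maximal ideal $\mathfrak n$, then $\mu\in\bQ$.
\end{lemma}

\begin{proof}
The image of $\Spec A$ in $\Spec\bZ[\mu]$ contains a dense open subset. All closed points of this subset have a prime field as residue field. This is impossible if $\mu$ is transcendental. If $\mu$ is algebraic, it means that almost all primes split completely in $\bQ(\mu)$, and then $\mu\in\bQ$ by the Chebotarev density theorem.
\end{proof}

\begin{proposition}\label{prop:rational}
The map $\Gamma_*(\cA)\otimes_\bZ k[\beta^{\pm1}]\to HH_*(\cA)$ is injective. In particular $\Gamma_*(\cA)\otimes\bQ$ has dimension at most $d(\cA)$.
\end{proposition}

\begin{proof}
Suppose not. Then there are homogeneous classes $x_0,\dots,x_r\in K_*(\cA)$ whose Chern characters are independent over $\bQ$ but dependent over $k[\beta^{\pm1}]$. Take $r$ minimal. Then $\ch x_1,\dots,\ch x_r$ are part of a homogeneous basis of $HH_*(\cA)$, and
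\[
\ch x_0=\sum_{i=1}^r\mu_i\beta^{m_i}\ch x_i,\qquad\mu_i\in k^\times,\quad m_i\in\bZ.
\]
Spread out these data by Lemma~\ref{lem:spread}, with $\mu_i\in A^\times$.

Let $\mathfrak n$ be a maximal ideal of $A$, of residue characteristic $p$, and let $\kappa$ be any finite extension of $A/\mathfrak n$. Since $A$ is smooth over $\bZ$, the map $A\to\kappa$ lifts to $\cO=W(\kappa)$. Define $\gamma\in F_1^\times$ by $\psi_1(u)=\gamma u$. For $a\in\cO^\times$, apply Proposition~\ref{prop:good} with $j=1$, and write $[x_i]\in L_1$ for the trace of $x_i$. By \eqref{eq:closed}, the elements $[x_1],\dots,[x_r]$ are part of a basis of $L_1$, and
\[
[x_0]\equiv\sum_i\mu_ia^{m_i}u^{m_i}[x_i]\pmod z .
\]
By \eqref{eq:open},
\[
[x_0]=\sum_i\sigma(\mu_ia^{m_i})\gamma^{m_i}u^{m_i}[x_i].
\]
Compare coefficients and use Lemma~\ref{lem:sigma}. We find that $\gamma^{m_i}$ is a unit of $\cO_1$, and that
\begin{equation}\label{eq:congruence}
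(\mu_ia^{m_i})^{p-1}\gamma^{m_i}=1\quad\text{in }\kappa .
\end{equation}
The element $\gamma$ does not depend on $a$. Hence $a^{m_i(p-1)}=1$ for all $a\in\kappa^\times$. As $\kappa$ can be arbitrarily large, $m_i=0$. Now \eqref{eq:congruence} says that the image of $\mu_i$ in $A/\mathfrak n$ lies in $\mathbb F_p$. By Lemma~\ref{lem:kronecker} every $\mu_i$ is rational, which contradicts the independence over $\bQ$.
\end{proof}

\begin{theorem}\label{thm:main}
The abelian group $\Gamma_*(\cA)$ is free of finite rank.
\end{theorem}

\begin{proof}
The group is torsion-free. By Proposition~\ref{prop:rational} only finitely many $\Gamma_n(\cA)$ are nonzero, so we may fix $n$. Choose $x_1,\dots,x_r\in K_n(\cA)$ whose Chern characters form a basis of $\Gamma_n(\cA)\otimes\bQ$. By the same proposition they are part of a homogeneous basis of $HH_*(\cA)$. Spread out these data over an admissible ring $A\subset k$, \'etale over $\bZ[s_1,\dots,s_q]$, and let $k_0$ be its fraction field.

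For each prime $p$ we choose an embedding of $k_0$ into a finite extension $F$ of $\bQ_p$. This is possible because $\bQ_p$ has infinite transcendence degree. If $p$ is not invertible in $A$, we can arrange that $A$ maps into $\cO$. Indeed, take a finite residue field $\kappa$ of $A$ of characteristic $p$, and lift the images of the $s_i$ to algebraically independent elements of $W(\kappa)$. By \'etaleness we get a map $A\to W(\kappa)$. It is injective, because it is injective on $\bZ[s_1,\dots,s_q]$. In all cases, extend $k_0\to F$ to an embedding of $k$ into a sufficiently large complete algebraically closed extension $C$ of $F$. By Lemma~\ref{lem:even}(1),
\[
\cA\otimes_kC\simeq\bigl(\cA_A\otimes_{R_A}F[\beta^{\pm1}]\bigr)\otimes_FC .
\]

Theorem~\ref{thm:local} now gives an integer $m_p\geq0$ with the following property: if $y\in K_n(\cA)$ and we write $\ch y=\sum c_i\ch x_i$ with $c_i\in\bQ$, then each $c_i$ has $p$-adic valuation at least $-m_p$. By Corollary~\ref{cor:good} we may take $m_p=0$ unless $p$ is invertible in $A$. Only finitely many primes are invertible in $A$. Hence $\Gamma_n(\cA)$ is contained in the finitely generated group
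\[
\Bigl(\prod_pp^{-m_p}\Bigr)\sum_i\bZ\,\ch x_i .\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:imain}. For the applications, recall that $\cA^{\op}\otimes\cA$ is the category of $k[\beta^{\pm1}]$-linear endofunctors of $\cA$, and is smooth and proper. By duality, $HH_0(\cA^{\op}\otimes\cA)$ is the ring of degree zero endomorphisms of $HH_*(\cA)$, and the Chern character of an endofunctor $\Phi$ is the induced map $\Phi_*$. So the maps $\Phi_*$ form a subring
\[
\Gamma_0(\cA^{\op}\otimes\cA)\subset\End_k(HH_0(\cA))\times\End_k(HH_1(\cA)).
\]
By Theorem~\ref{thm:imain}, its additive group is free of rank at most $d(\cA)^2$.

\begin{theorem}\label{thm:char}
For every $k[\beta^{\pm1}]$-linear endofunctor $\Phi$ of $\cA$ and for $i=0,1$, the characteristic polynomial of $\Phi_*$ on $HH_i(\cA)$ has integer coefficients.
\end{theorem}

\begin{proof}
The map $\Phi_*$ lies in a ring which is finite over $\bZ$, so its eigenvalues are algebraic integers. It remains to show that each coefficient $\mu$ of the characteristic polynomial is rational.

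Spread out $\Phi$ and a basis of $HH_*(\cA)$ in degrees $0$ and $1$ by Lemma~\ref{lem:spread}, so that $\mu\in A$. Let $\mathfrak n$ be a maximal ideal of $A$, put $\kappa=A/\mathfrak n$, lift $A\to\kappa$ to $W(\kappa)$, and apply Proposition~\ref{prop:good} with $a=1$ and $j=1$. Then $\Phi$ acts on the degree $i$ part of $L_1$, which is a finite free $\cO_1$-module. Consider the corresponding coefficient of the characteristic polynomial of this action. By \eqref{eq:open} it equals $\sigma(\mu)$, and by \eqref{eq:closed} it is congruent to $\mu$ modulo $z$. Lemma~\ref{lem:sigma} gives $\mu^p=\mu$ in $\kappa$, and Lemma~\ref{lem:kronecker} gives $\mu\in\bQ$.
\end{proof}

\begin{corollary}\label{cor:aut}
The image of the group of $k[\beta^{\pm1}]$-linear autoequivalences of $\cA$ in the automorphism group of $HH_*(\cA)$ is isomorphic to a subgroup of $GL_q(\bZ)$ with $q\leq d(\cA)^2$. It is virtually torsion-free, and its solvable subgroups are polycyclic.
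\end{corollary}

\begin{proof}
The image consists of units of the ring $\Gamma_0(\cA^{\op}\otimes\cA)$, and so it acts faithfully on this ring by left multiplication. The last two assertions hold for every subgroup of $GL_q(\bZ)$, by the classical theorems of Minkowski and Mal'cev.
\end{proof}

\end{document}
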